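\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ball}{\mathrm{Ball}}

\begin{document}

\title{Online Constrained Forest Problems with Constant Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the online constrained forest problem when the algorithm may occasionally delete an edge. For every $L\ge2$ we give a deterministic polynomial-time algorithm that is $O(\log\min\{L,k\})$-competitive and deletes at most $k/L$ edges in total, where $k$ is the number of terminals. This trade-off is optimal. For $L>k$ it is the $O(\log k)$ bound of Qian, Umboh, and Williamson. For constant $L$ it gives a constant competitive ratio with constant amortized recourse, where the best previous result, for the special case of Steiner forest, needed recourse $O(\log k)$. We also show that amortization is necessary: a deterministic algorithm that changes $O(1)$ edges per request has competitive ratio $\Omega(\log\log k)$, even for Steiner forest on a line.
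\end{abstract}

\section{Introduction}

A network is rarely designed all at once. Its customers appear over time, and each must be served before the next is known. The theory of online algorithms usually treats every construction decision as final, but a link can often be taken down, provided that this happens rarely. The number of changes an algorithm makes is called its {\em recourse}. This paper determines how the cost of the network depends on the total recourse for a broad class of connectivity problems.

Our running example is the {\em Steiner forest problem}, also called the generalized Steiner tree problem. Pairs of {\em terminals} in a metric space arrive one at a time, and we must keep a set of edges that connects each pair seen so far. An algorithm is {\em $\alpha$-competitive} if its cost is always at most $\alpha$ times that of the cheapest such set. Throughout, $k$ is the number of terminals.

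To see why deletions help, let the terminals be $0,1,\frac12,\frac14,\frac34,\frac18,\ldots$ on the real line, each paired with $0$. The optimal cost stays at $1$. Yet the $m$th terminal needs a new edge of length about $1/m$, so an algorithm that never deletes an edge pays $\Omega(\log k)$.

Without deletions, the best competitive ratio is known. Imase and Waxman \cite{IW} show that it is $\Theta(\log k)$ for Steiner tree, and Berman and Coulston \cite{BC} obtain $O(\log k)$ for Steiner forest. The {\em constrained forest problems} of Goemans and Williamson \cite{GW} are more general: a requirement is a {\em proper} $0$-$1$ function on vertex sets, which can also express $T$-joins, point-to-point connections, and partitions into parts whose sizes are multiples of a given number. When such functions arrive online, Hajiaghayi, Liaghat, and Panigrahi \cite{HLP} and Qian, Umboh, and Williamson \cite{QUW} give $O(\log k)$-competitive algorithms.

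With deletions, much more is known for trees than for forests. For Steiner tree, Megow, Skutella, Verschae, and Wiese \cite{MSVW} achieve a constant ratio with $O(k)$ changes in total, and Gu, Gupta, and Kumar \cite{GGK} do so with one new edge and one swap per arrival. Gupta and Kumar \cite{GK14} ask for a similar result for Steiner forest, even an amortized one, and Qian et al.\ \cite{QUW} ask the same for constrained forests. The closest result is that of Long, Mahabadi, Sarkar, and Tarnawski \cite{LMST}. For Steiner forest and $1\le\lambda\le\log k$, they obtain ratio $O((\log k)/\lambda)$ with $O(\lambda k)$ changes. Thus a constant ratio costs them $O(\log k)$ changes per arrival.

We show that $O(1)$ changes per terminal suffice, for every online constrained forest problem. More precisely, for each $L\ge2$ we achieve ratio $O(\log\min\{L,k\})$ with at most $k/L$ deletions and $k+k/L$ insertions (Theorem \ref{main}). No algorithm with $k/L$ deletions does better by more than a constant factor (Theorem \ref{tight}). One would like to go further and bound the changes at every arrival, as Gu et al.\ do for trees. We prove that this is impossible: a deterministic Steiner forest algorithm that makes at most $\beta$ changes per pair has ratio $\Omega(\log(\log k/\log\beta))$ (Theorem \ref{worst}).

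The idea of the algorithm is as follows. By default it treats all terminals as one Steiner tree instance, joining them at distances $1,2,4,\ldots$. This is wasteful only where the optimal forest has separate trees. Whenever the cost is too high, we spread a unit of {\em charge} over the terminals in proportion to what they cost us. Charge buys regions inside which terminals stop being joined to others. Once an optimal tree holds charge proportional to its length, it causes no further waste. So at least half of each new unit goes to trees that are still below this amount, and the total charge is linear in the optimum. Because the charge is bounded and only grows, the short edges, which are the numerous ones, rarely need to be rebuilt.

The rest of the paper is organized as follows. Section \ref{sec:prelim} sets up the model. Section \ref{sec:alg} gives the algorithm for well-behaved Steiner forest instances, and Section \ref{sec:proper} reduces the general problem to these. Section \ref{sec:lower} proves the lower bounds, and Section \ref{sec:conc} lists open questions.

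Several of our ingredients come from earlier work. Clustering at geometric scales is the framework of \cite{GGK,GK15,LMST}. Paying for facilities in proportion to connection costs goes back to Meyerson \cite{M01}, and we batch the charge by the logarithmic method of Bentley and Saxe \cite{BS}. Our reduction uses moats with budgets, as in the prize-collecting clustering of Bateni, Hajiaghayi, and Marx \cite{BHM}, and the actively connected sets of Ahmadi et al.\ \cite{AGHJM} and Gupta and Traub \cite{GT}. The sparsification in Lemma \ref{sparse} is a variant of the ball arguments of \cite{BC,LMST}. The adversary of Theorem \ref{worst} is inspired by Meyerson's parking permit problem \cite{M05}.

\section{Preliminaries}
\label{sec:prelim}

Let $(V,d)$ be a finite metric space. If the input is a graph, $d$ is its shortest-path metric, after the edges of cost zero have been bought and contracted. A function $f:2^V\to\{0,1\}$ is {\bf proper} if $f(\emptyset)=0$, $f(S)=f(V\setminus S)$, and $f(S\cup T)\le\max\{f(S),f(T)\}$ for disjoint $S,T$. Applying the last property to $S\setminus T$ and $T$, and then to $V\setminus S$ and $T$, gives
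\begin{equation}\label{remove}
f(S\setminus T)=f(S)\qquad\text{whenever } T\subseteq S \text{ and } f(T)=0 .
\end{equation}
A point $v$ with $f(\{v\})=1$ is a {\bf terminal} of $f$. An edge set $F$ {\bf satisfies} $f$ if some edge of $F$ leaves each $S$ with $f(S)=1$. Equivalently, $f$ vanishes on every component of $(V,F)$.

In time step $i$ a proper function $f_i$ arrives, and we must satisfy the proper function $g_i=\max\{f_1,\ldots,f_i\}$. Let $R_i$ be its set of terminals, let $k=|R_i|$, and let $\OPT_i$ be the least cost of satisfying it. In the Steiner forest problem, $f_i(S)=1$ when $S$ contains exactly one terminal of the $i$th pair.

We count recourse as in \cite{GGK,LMST,MSVW}. An edge of the algorithm is a pair $uv$ of current terminals and costs $d(u,v)$; in a graph it stands for a shortest path. Each insertion or deletion of an edge is one change. The optimum may use any points of $V$. We write $c(F)$ for the cost of $F$.

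We use two standard facts. First, doubling and shortcutting turns a tree into a path of at most twice the cost through any chosen subset of its vertices. Second, $V$ embeds isometrically in $\ell_\infty^{|V|}$. In the proofs we draw edges as straight segments in this space, and $\Ball(v,r)$ is a closed ball in it.

A {\bf demand} is a pair of distinct terminals to be connected, and its {\bf length} is their distance. A set of demands is {\bf $B$-bounded} if
\begin{enumerate}
\item[(B1)] there are vertex-disjoint paths of total cost at most $B$ such that the two terminals of each demand lie on a common path, and
\item[(B2)] for every $r>0$, at most $B/r$ demands are longer than $r$.
\end{enumerate}
Subsets of $B$-bounded sets are $B$-bounded.

We need the Lagrangian-preserving form of the prize-collecting Steiner tree algorithm of \cite{GW}; see \cite[Theorem 4.1]{FFFP} for the unrooted version. Given a finite metric space with nonnegative weights $w$ on its points, it finds in polynomial time a tree $Z$ such that
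\begin{equation}\label{lmp}
w(Z)-c(Z)/2\ \ge\ w(T)-c(T)\qquad\text{for every tree } T \text{ on a subset of the points.}
\end{equation}

\begin{lemma}\label{cores}
Given nonnegative weights $w$ on $V$, one can compute in polynomial time disjoint trees on the support of $w$, called the {\bf cores} of $w$, with the following properties. Each core $Z$ has $c(Z)\le2w(Z)$. Each path $P$ with $w(P)\ge2c(P)>0$ shares a vertex with a core $Z$ that has $w(Z)\ge c(P)$.
\end{lemma}

\begin{proof}
Start with the support of $w$. Repeatedly find a tree $Z$ satisfying \eqref{lmp} on the remaining points and remove its vertices. Comparing with a single point gives $c(Z)\le2w(Z)$. Let $Z$ be the first core that meets $P$. When $Z$ was found, all points of $P$ with positive weight remained. Shortcutting $P$ to them and applying \eqref{lmp} gives $w(Z)\ge w(P)-c(P)\ge c(P)$.
\end{proof}

\section{The Algorithm and Its Analysis}
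\label{sec:alg}

In this section we are given $B=2^J$, for an integer $J\ge1$. Demands arrive one at a time. Each is longer than $1$, and together they form a $B$-bounded set.

\subsection{The Charging Algorithm}

The {\bf levels} are $j=0,\ldots,J$, and level $j$ works at distance $2^j$. Level $j$ belongs to {\bf tier} $\lfloor\sqrt j\rfloor$, so tier $h$ starts at level $h^2$ and has at most $2h+1$ levels. A demand with length in $(2^{\sigma-1},2^\sigma]$ has {\bf size} $\sigma$, where $1\le\sigma\le J$. It is {\bf born} at level $\lfloor\sigma/2\rfloor$ and belongs to the tier of that level.

A new demand is {\bf pending}, and is served by the direct edge between its terminals. When the pending demands of tier $h$ have total length at least $2^{-h}B$, they are all {\bf admitted}, and their direct edges are dropped.

The algorithm places charge on terminals in {\bf steps}. Step $s$ adds a probability vector $\nu_s$, and $m$ denotes the number of steps so far. For real $0\le a\le b\le m$, let $\mu[a,b]=\int_a^b\nu_{\lceil x\rceil}\,dx$. The whole charge is $\mu=\mu[0,m]$. Let $m_h$ be the largest multiple of $4^{-h}B$ not exceeding $m$, and let $m_{-1}=0$. For each tier $h$, define the {\bf block} $\mu_h=\mu[m_{h-1},m_h]$ and the {\bf recent charge} $\mu'_h=\mu[m_h,m]$. Thus
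\begin{equation}\label{split}
\mu=\mu_0+\cdots+\mu_h+\mu'_h .
\end{equation}
The cores of block $h$ are those that Lemma \ref{cores} computes for the weights $w=2^h\mu_h$. For such a core, $w(Z)$ refers to these weights.

For a level $j$ in tier $h$, the {\bf stop set} $U_j$ consists of the terminals $v$ such that
\begin{enumerate}
\item[(i)] $\mu'_h(\Ball(v,2^j))\ge2^{j-h}$, or
\item[(ii)] $v$ is within distance $2^j$ of a vertex of a core $Z$ of one of the blocks $0,\ldots,h$, where $2^{j-1}<w(Z)\le2^j$.
\end{enumerate}
A demand is {\bf stopped} at level $j$ if its length is at most $2^j$ and both of its terminals lie in $U_j$. The {\bf active set} $A_j$ consists of the terminals of those admitted demands that are born at a level at most $j$ and are not stopped at any level below $j$.

Join two terminals of $A_j$ if their distance is at most $2^j$. The components of this graph are the {\bf clusters} of level $j$, and $N_j$ is their number. We set $A_{-1}=\emptyset$ and $N_{-1}=0$. The algorithm adds charge while
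\[
\Pi=\sum_j2^jN_j
\]
exceeds $\kappa B$, where $\kappa=34000$. In a step, it picks one terminal from each cluster of each level $j$ and gives it charge $2^j/\Pi$. The total is one unit. All the sets above are then recomputed.

The edges are updated less often than these sets. The solution consists of the direct edges of pending demands and one edge set $E_j$ for each level. To {\bf rebuild} $E_j$, start from the partition of $A_{j-1}\cup A_j$ into the clusters of level $j-1$ and singletons. Scan the pairs of $A_j$ at distance at most $2^j$, and keep a pair if it joins two different classes, merging them. At most $N_{j-1}+|A_j\setminus A_{j-1}|$ pairs are kept. Accordingly, the {\bf price} of tier $h$ is
\[
p_h=\sum_{j\text{ in tier }h}2^j\bigl(N_{j-1}+|A_j\setminus A_{j-1}|\bigr).
\]
Rebuilding a tier means rebuilding all its sets $E_j$ and storing $\hat p_h=p_h$. An {\bf event} of tier $h$ is an admission in tier $h$ or a change of $m_h$. Figure \ref{alg} gives the whole algorithm. We call one pass through its main loop an {\bf update}.

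\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.85\textwidth}
\begin{tabbing}
\qquad\=\qquad\=\kill
Set $m=0$, all $E_j=\emptyset$, and all $\hat p_h=0$\\
For each demand that arrives\\
\> Make it pending, and let $h$ be its tier\\
\> If the pending demands of tier $h$ have total length at least $2^{-h}B$, admit them\\
\> While $\Pi>\kappa B$, perform a charging step\\
\> If some tier $h$ had an event in this update or has $p_h\le\hat p_h-2^{-h}B$\\
\>\> Rebuild the lowest such tier and all tiers above it\\
\> Output $\bigcup_jE_j$ together with the direct edges of the pending demands
\end{tabbing}
\end{minipage}}
\caption{The algorithm for $B$-bounded demands.}\label{alg}
\end{figure}

We will see that there are at most $10B$ steps. There are at most $B$ demands by (B2), so the running time is polynomial in $B$ and the input size.

\subsection{The Analysis}

The goal of this section is the following theorem.

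\begin{theorem}\label{core}
There is an absolute constant $\gamma\ge1$ such that the algorithm of Figure \ref{alg} always connects all demands, always has cost at most $\gamma B$, and makes at most $\gamma B$ changes in total.
\end{theorem}

Lemma \ref{feas} establishes feasibility. Lemmas \ref{balls} to \ref{sat} show that the paths of (B1) that hold enough charge account for only $O(B)$ of $\Pi$. Lemma \ref{charge} deduces that the total charge is $O(B)$. It then remains to count the rebuilds.

\begin{lemma}\label{feas}
After each update, all demands are connected.
\end{lemma}

\begin{proof}
Let $t_h$ be the last update that rebuilt tier $h$, or the start if there was none. Then $t_0\le t_1\le\cdots$, and no tier up to $h$ has had an event since $t_h$. So, for these tiers, the admitted demands and the blocks have not changed since $t_h$, and the recent charges have only grown. Hence for each level $j$ in these tiers, $A_j$ has only shrunk since $t_h$. In particular, each later cluster of level $j$ is contained in a cluster of time $t_h$.

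We claim that for $j$ in tier $h$, the edges $E_0\cup\cdots\cup E_j$ connect each level-$j$ cluster of time $t_h$. By the construction of $E_j$, it suffices that the lower sets connect each level-$(j-1)$ cluster of time $t_h$. This follows by induction on $j$, using the containment above if $j-1$ lies in tier $h-1$. Consequently all current clusters are connected.

An admitted demand of size $\sigma$ is born by level $\sigma$ and cannot be stopped below that level. So its terminals share a cluster of level $\sigma$. Pending demands have their direct edges.
\end{proof}

\begin{lemma}\label{balls}
Suppose $m\le10B$. Then the cores of all blocks have total weight at most $14B$. Moreover, each $U_j$ can be covered by $n_j$ balls of radius $3\cdot2^j$, where $\sum_j2^jn_j\le34B$.
\end{lemma}

\begin{proof}
Block $0$ has mass at most $10B$, and block $h\ge1$ has mass at most $4^{1-h}B$. So the total weight is at most $10B+\sum_{h\ge1}2^h4^{1-h}B=14B$.

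A core used in (ii) at level $j$ has cost at most $2\cdot2^j$, so one ball covers all terminals that it puts in $U_j$. Since $2^j<2w(Z)$, these balls contribute at most $28B$ to the sum.

Among the terminals satisfying (i), choose a maximal set with pairwise distances greater than $2\cdot2^j$. The balls of radius $3\cdot2^j$ around them cover the rest. The balls of radius $2^j$ around them are disjoint, and $\mu'_h$ has mass at most $4^{-h}B$. So we have chosen at most $2^{-h}B/2^j$ terminals, and these balls contribute at most $\sum_h(2h+1)2^{-h}B=6B$.
\end{proof}

Fix the paths of (B1) for the entire demand sequence, and call them the {\bf reference paths}. We may assume that each carries a demand and so has cost greater than $1$. At any moment, let $X$ be the union of the reference paths and all current cores, drawn as segments. If $m\le10B$, these segments have total length at most $29B$.

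A cluster $C$ of level $j$ is {\bf open} if some connected component of $X$ contains both a point of $C$ and a point at distance at least $2^j/4$ from $C$. Otherwise it is {\bf closed}.

Each open cluster has a piece of $X$ of length $\Omega(2^j)$ around it. Clusters of many levels could use the same piece, but only if the terminals near that piece are stopped again and again. The next lemma charges this reuse to the balls of Lemma \ref{balls}.

\begin{lemma}\label{open}
Suppose $m\le10B$, and let $O_j$ be the number of open clusters of level $j$. Then $\sum_j2^jO_j\le16856B$.
\end{lemma}

\begin{proof}
The {\em ring} of a level-$j$ cluster $C$ is the set of points whose distance from $C$ lies in $[2^j/8,2^j/4]$. Distinct clusters of level $j$ are more than $2^j$ apart. So their rings are more than $2^j/2$ apart, and each ring is at distance at least $2^j/8$ from $A_j$.

Enlarge each ball covering $U_i$ to radius $4\cdot2^i$, and call the result a {\em zone} of level $i$. At level $j$, a zone of level $i\le j-4$ is {\em old}. An old zone has diameter at most $2^j/2$, so it meets at most one ring of level $j$.

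An {\em object} is a point of $X$ or a zone. A point is {\em exposed} at level $j$ if it lies in no old zone. A zone is exposed at level $j$ if it is old and is not contained in an old zone of higher level. Every point of $X$ is exposed or lies in an exposed zone. An object {\em pays} at level $j$ if it is exposed and meets a ring of that level.

Let $C$ be an open cluster of level $j$. The $1$-Lipschitz function $d(\cdot,C)$ maps the part of $X$ in the ring of $C$ onto an interval of length $2^j/8$. Hence $2^j/8$ is at most the length of the exposed part of $X$ in the ring, plus the diameters of the exposed zones that meet the ring. Summing over $C$, we see that $2^jO_j/8$ is at most the length of the points that pay at level $j$ plus the diameters of the zones that do.

We claim that an object $o$ pays at no more than seven levels. Let $j$ be the first. Then $o$ has diameter at most $2^j/2$ and meets a ring of level $j$, so $o\subseteq\Ball(v,2^j)$ for some $v\in A_j$. Let $i\ge j$ be maximal such that $v\in A_j\cap\cdots\cap A_i$.

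If $o$ pays at a level $j'\in[j,i]$, then $2^{j'}/8\le2^j$, because $v\in A_{j'}$. This allows four levels. If $i<J$, then $v\notin A_{i+1}$, so $v\in U_i$. Therefore $o$ is contained in a zone of level $i$. If $o$ is itself a zone, its level is at most $j-4<i$. In either case $o$ is not exposed at any level from $i+4$ on. This allows three more levels and proves the claim.

A zone of level $i$ has diameter at most $8\cdot2^i$. By Lemma \ref{balls},
\[
\sum_j2^jO_j\ \le\ 8\cdot7\,(29B+8\cdot34B)=16856B. \qedhere
\]
\end{proof}

A reference path $P$ is {\bf saturated} if $\mu(P)\ge4c(P)$.

\begin{lemma}\label{sat}
Suppose $m\le10B$, and let $N'_j$ be the number of level-$j$ clusters that contain a terminal of a saturated path. Then $\sum_j2^jN'_j\le\kappa B/2$.
\end{lemma}

\begin{proof}
Let $P$ be saturated. Let $i$ be the level with $2^{i-1}<c(P)\le2^i$, and let $h$ be its tier. Since $2^{1-h}+\sum_{q=0}^h2^{1-q}=4$, equation \eqref{split} leaves two cases.

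In the first case, $\mu'_h(P)\ge2^{1-h}c(P)>2^{i-h}$. Then every terminal of $P$ satisfies (i) at level $i$, so all demands on $P$ are stopped there. Hence $P$ meets $A_j$ only if $2^{j-1}<c(P)$.

In the second case, $2^q\mu_q(P)\ge2c(P)$ for some $q\le h$. By Lemma \ref{cores}, $P$ shares a vertex with a core $Z$ of block $q$ that has $w(Z)\ge c(P)$. Define $i'\ge i$ by $2^{i'-1}<w(Z)\le2^{i'}$. If $i'\le J$, its tier is at least $q$, so every terminal of $P$ satisfies (ii) at level $i'$, and all demands on $P$ are stopped there. Hence $P$ meets $A_j$ only if $2^{j-1}<w(Z)$.

A component of $X$ that meets a closed level-$j$ cluster stays within distance $2^j/4$ of it, so it meets no other cluster of that level. Assign each closed cluster that meets a saturated path $P$ to $P$ in the first case, and to $Z$ in the second. Each path or core receives at most one cluster per level. So the values $2^j$ of its clusters sum to at most $4c(P)$ or $4w(Z)$, respectively. The closed clusters therefore contribute at most $4B+56B$. Adding Lemma \ref{open} gives less than $17000B=\kappa B/2$.
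\end{proof}

\begin{lemma}\label{charge}
The algorithm performs at most $10B$ steps.
\end{lemma}

\begin{proof}
Consider a step that starts with $m\le10B$. Since $\Pi>\kappa B$, Lemma \ref{sat} shows that at least half of its charge goes to paths that are unsaturated at the start of the step. A path $P$ receives at most $4c(P)+1\le5c(P)$ in steps that start while it is unsaturated. So the first $10B+1$ steps, if they all took place, would give $(10B+1)/2\le5B$, which is false.
\end{proof}

We can now finish the analysis.

\begin{proof}[Proof of Theorem \ref{core}]
Feasibility is Lemma \ref{feas}. By Lemma \ref{charge}, every update ends, and it ends with $\Pi\le\kappa B$.

By (B2), at most $2B/2^\sigma$ demands have size $\sigma$. The set $A_j\setminus A_{j-1}$ contains only terminals of demands born at level $j$, so it has at most $6B/4^j$ elements. Hence $\sum_hp_h\le2\Pi+12B\le3\kappa B$ at the end of each update. The edges of tier $h$ then cost at most $\hat p_h\le p_h+2^{-h}B$, and its pending demands cost at most $2^{-h}B$. The total cost is at most $(3\kappa+4)B$.

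Next we count events. The demands of one size have total length at most $2B$, and tier $h$ contains demands of at most $2(2h+1)$ sizes. So it has at most $4(2h+1)2^h\le10\cdot4^h$ admissions. By Lemma \ref{charge}, $m_h$ changes at most $10\cdot4^h$ times.

Let $a_h$ be the number of rebuilds of tier $h$, with $a_{-1}=0$. At most $a_{h-1}+20\cdot4^h$ of them are forced by a lower tier or by an event. Each of the others lowers $\hat p_h$ by at least $2^{-h}B$. Since $\hat p_h$ starts at $0$ and stays in $[0,3\kappa B]$, we get
\[
a_h\le(a_{h-1}+20\cdot4^h)(1+3\kappa2^h),\qquad\text{and hence}\qquad a_h\le2^{h^2/2+O(h+1)} .
\]
All levels of tier $h$ are at least $h^2$, so the tier never holds more than $3\kappa B/2^{h^2}$ edges. The rebuilds therefore make at most $\sum_h6\kappa B\,a_h2^{-h^2}=O(B)$ changes. Finally, there are at most $B$ direct edges, and each is inserted once and deleted at most once.
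\end{proof}

\section{Online Network Design with Proper Functions}
\label{sec:proper}

We now remove the assumptions of the previous section. The main result is the following.

\begin{theorem}\label{main}
For every $L\ge2$ there is a deterministic polynomial-time algorithm for the online constrained forest problem with the following guarantee. At the end of each time step $i$, with $k=|R_i|$, its solution satisfies $g_i$ and costs $O(\log\min\{L,k\})\cdot\OPT_i$. Up to that time it has deleted at most $k/L$ edges and inserted at most $k+k/L$ edges.
\end{theorem}

For $L>k$ nothing is deleted, so Theorem \ref{main} contains the main theorem of \cite{QUW}.

We first replace each proper function by sets of terminals to be connected. A {\bf moat process} starts from a partition of some terminals into {\bf moats}, with every terminal at radius $0$. The radii of all terminals in {\em active} moats grow at unit rate. When two terminals $u,v$ in different moats have radii summing to $d(u,v)$, their moats merge along the edge $uv$. Simultaneous merges are done one at a time. If $u$ and $v$ start in different moats, the total growth of the moats containing exactly one of them is at most $d(u,v)$, with equality if $uv$ is a merge edge.

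The {\bf $f$-process} is that of \cite{GW}. It starts with the terminals of $f$ as singletons, and a moat $S$ is active when $f(S)=1$. Each active moat has a {\bf kernel}, initially its one terminal. When an active moat merges with an inactive one, the result is active by \eqref{remove} and keeps the kernel. When two active moats merge, their kernels are united. If the result is inactive, the united kernel stops being a kernel and is output as a {\bf bundle}.

By induction and \eqref{remove}, every moat is a union of bundles and at most one kernel, and $f$ vanishes on every bundle. At the end, the bundles partition the terminals of $f$. So any edge set that connects each bundle satisfies $f$.

We run a separate process for each $f_i$. The next lemma says that their choices are compatible. Its proof comes at the end of the section.

\begin{lemma}\label{bundles}
Some forest of cost at most $10\,\OPT_i$ connects each bundle of each of $f_1,\ldots,f_i$.
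\end{lemma}

Next we produce a bounded set of demands. List pairs that span each new bundle, and process them one at a time. Let $\ell_v$ be the largest length of a pair so far that contains $v$. Call $u,v$ {\bf eligible} if $d(u,v)\le\min\{\ell_u,\ell_v\}$ and the demands issued so far do not connect them. After each pair, as long as there are eligible terminals, issue the closest eligible two as a demand. The demands form a forest on $R_i$, so there are fewer than $k$ of them. They connect every pair, and so any edge set that connects them satisfies $g_i$.

\begin{lemma}\label{sparse}
The demands issued up to time step $i$ are $(40\,\OPT_i)$-bounded.
\end{lemma}

\begin{proof}
Let $H$ be the forest of Lemma \ref{bundles}. The value $\ell_v$ is at most the cost of the tree of $H$ containing $v$. Regard the demands as edges between the trees of $H$, and take a rooted spanning forest of this graph. Each of its edges costs at most as much as the child tree. Adding these edges to $H$ connects all demands at cost at most $2c(H)$. Doubling and shortcutting gives (B1).

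For (B2), fix $r$ and build a set $N$ as follows. When $\ell_v$ first exceeds $r$, add $v$ to $N$ if no point of $N$ is within distance $r$ of it. Suppose a demand $uv$ longer than $r$ is issued. Then $\ell_u>r$, so some $u'\in N$ has $d(u,u')\le r<\min\{\ell_u,\ell_{u'}\}$. Since $uv$ is the closest eligible pair, $u$ is already connected to $u'$. The same argument applies to $v$. So the demand merges two components that both meet $N$, and there are at most $|N|$ such demands. The balls of radius $r/2$ around the points of $N$ are disjoint, and $H$ has length at least $r/2$ in each. Hence $|N|\le2c(H)/r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In each time step, run the $2$-approximation algorithm of \cite{GW} on $g_i$. Let $B$ be the least power of two that is at least $40$ times every cost it has returned. Then $40\,\OPT_i\le B\le160\,\OPT_i$. A {\em phase} is a maximal run of time steps with the same $B$. Each phase serves only the demands issued in it, which are $B$-bounded by Lemma \ref{sparse}. When a phase ends, its edges are kept forever.

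Let $\Lambda$ be the least power of two that is at least $12\gamma L$. Suppose the current phase has $n$ demands so far. Let $\hat n$ be the least power of two that is at least $n$, and let $\tau=\Lambda B/\hat n$. Demands of length at most $\tau$ are {\em short}, and we serve them by direct edges. The others exist only if $\hat n>\Lambda$. We give them to the algorithm of Figure \ref{alg}, with distances divided by $\tau$ and with bound $B/\tau=\hat n/\Lambda$. When $\hat n$ doubles, we discard this run and start a new one with all demands of the phase that are no longer short. The running time is polynomial, since $\hat n/\Lambda\le2k$.

By Theorem \ref{core}, the current run costs at most $\gamma B$. By (B2), the short demands cost at most
\[
\int_0^{\min\{\tau,B\}}\min\{n,B/r\}\,dr\ \le\ B\bigl(1+\ln\min\{\Lambda,n\}\bigr).
\]
The values of $B$ at least double from phase to phase. So all phases together cost $O(\log\min\{L,k\})\cdot\OPT_i$.

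For each value $\hat n>\Lambda$, the run makes at most $\gamma\hat n/\Lambda$ changes, and discarding it deletes at most as many edges. By (B2), at most $\hat n/\Lambda$ demands stop being short when that run starts. The values of $\hat n$ in a phase sum to less than $4n$. So these changes number at most $12\gamma n/\Lambda\le n/L$ in the phase, and at most $k/L$ overall. The only other changes are the insertions of short demands, at most one per demand.
\end{proof}

It remains to prove Lemma \ref{bundles}. We compare all the $f$-processes with a single process that depends only on the optimal solution.

\begin{proof}[Proof of Lemma \ref{bundles}]
Turn the trees of an optimal solution for $g_i$ into paths on $R_i$, of total cost at most $2\,\OPT_i$. By \eqref{remove}, each of $f_1,\ldots,f_i$ vanishes on the vertex set of each path. In particular, each path has at least two terminals and positive cost. The {\em budget process} is the moat process that starts with these vertex sets as moats, where path $P$ has budget $2c(P)$. A moat is active while its budget is positive, and spends it at unit rate. Budgets add when moats merge.

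Fix $f\in\{f_1,\ldots,f_i\}$ and run the $f$-process alongside the budget process, doing the merges of the budget process first in case of ties. At any time, consider the finest partition of $R_i$ in which every path, kernel, and bundle lies within one class. A class is {\em live} if it contains a kernel. For a class $Y$, let $c(Y)$ be the cost of its paths. Let $y(Y)$ be the total growth so far of the $f$-moats whose kernel, at the time of growth, was a subset of $Y$.

We first show that $y(Y)\le c(Y)$. Let $S$ be one of these moats. Each bundle in $S$ lies inside or outside $Y$, so \eqref{remove} gives $f(S\cap Y)=f(S)=1$. Hence $f(S\cap P)=1$ for some path $P$ in $Y$. As $f(P)=0$, this path has terminals of $f$ both inside and outside $S$. So, after the paths of $Y$ are shortcut to the terminals of $f$, one of their edges leaves $S$. The total growth across any edge is at most its cost, which proves the bound.

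We claim that at all times:
\begin{enumerate}
\item[(a)] each $f$-moat, and hence each class, lies within a moat of the budget process;
\item[(b)] the remaining budget of each such moat is at least $\sum_Y(2c(Y)-y(Y))$, summed over the live classes $Y$ that it contains.
\end{enumerate}
Both hold initially. The terms in (b) are positive, so while (a) and (b) hold, each active $f$-moat lies in an active moat of the budget process. Every radius in the budget process is therefore at least the corresponding radius in the $f$-process, which preserves (a). During growth, a moat containing a live class spends at unit rate, while the sum in (b) falls at least that fast. Merges in the budget process preserve (b). So do merges in the $f$-process, because classes merge only when two kernels unite, and a class without a kernel never changes again. This proves the claim.

Consequently, when a bundle is output, it lies in one moat of the budget process, and its terminals have been in active moats of that process from the start. Therefore a moat that is inactive during some time interval contains each bundle entirely or not at all. This holds for all of $f_1,\ldots,f_i$ at once.

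With the paths contracted, the merge edges of the budget process form a forest. Keep the edges that lie between two terminals of a common bundle. By the last paragraph, an inactive moat is never left by exactly one kept edge. So at almost every time, the kept edges between different moats form a forest with no inactive leaf, and the active moats have average degree at most $2$ in it. Integrating over time, as in \cite{GW}, the kept edges cost at most twice the total budget, which is at most $8\,\OPT_i$. Together with the paths, they connect every bundle.
\end{proof}

\section{Lower Bounds on Recourse}
\label{sec:lower}

The example from the introduction shows that Theorem \ref{main} is optimal for all $L$ and $k$.

\begin{theorem}\label{tight}
An algorithm that deletes at most $k/L$ edges on instances with $k$ terminals has competitive ratio at least $\frac12\ln(\min\{L,k\}/3)$, even for Steiner tree on a line.
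\end{theorem}

\begin{proof}
Present the first $k$ terminals of $0,1,\frac12,\frac14,\frac34,\frac18,\ldots$. For $m\ge2$, the $m$th terminal is at distance at least $1/(2m)$ from all earlier ones, so its arrival forces a new edge of at least that length. At most $k/L$ of these edges are deleted. The rest cost at least $\sum_{m=\lfloor k/L\rfloor+2}^k1/(2m)\ge\frac12\ln(\min\{L,k\}/3)$, while the optimum is $1$.
\end{proof}

We now show that the recourse in Theorem \ref{main} must be amortized.

\begin{theorem}\label{worst}
Let $\beta\ge2$ be an integer. A deterministic online Steiner forest algorithm that inserts at most $\beta$ edges and deletes at most $\beta$ edges per pair has competitive ratio $\Omega(\log(\log k/\log\beta))$ on instances with at most $k$ terminals. This holds even if all terminals lie on a line.
\end{theorem}

The pairs will arrive in rounds of rapidly increasing length and rapidly decreasing number. The algorithm then never has time to revise the edges of an earlier round. We first study a game that captures this.

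Let $M$ be a multiple of $4$, and let there be $G$ rounds. An {\bf $i$-cell} is one of the intervals of length $\lambda_i=M^{i-G}$ that subdivide $[0,1]$. In round $i=1,\ldots,G$, the adversary requests some $i$-cells. The player answers with a union $Y_i$ of $i$-cells that contains them. With $Y_0=\emptyset$, the player pays $\sum_i|Y_i\setminus Y_{i-1}|$, where $|\cdot|$ is Lebesgue measure. Let $U$ be the union of all requests.

\begin{lemma}\label{game}
For each $K\ge1$ there is $G\le32^K$ such that, for every such $M$, the adversary can ensure that $|U|\ge4^{-K}$ and that the player pays at least $K|U|/32$.
\end{lemma}

\begin{proof}
Let $G_0=1$ and $G_q=16(G_{q-1}+1)$, and take $G=G_K$. An {\em attack} of depth $q$ that starts at time $s$ uses rounds $s+1,\ldots,s+G_q$. It works on an interval $I$ that is a union of $(s+G_q)$-cells.

An attack of depth $0$ requests all $(s+1)$-cells of $I$, and {\em succeeds} at time $s+1$. An attack of depth $q\ge1$ has $16$ consecutive stages of $G_{q-1}+1$ rounds each. Consider the stage from time $a$ to time $e$. If $|Y_a\cap I|\ge|I|/8$, the attack succeeds at time $a$ and does nothing more. Otherwise, for each $e$-cell $Q\subseteq I$ with $|Y_a\cap Q|\le|Q|/4$, it starts a child attack of depth $q-1$ at time $a$ on the leftmost quarter $Q^-$ of $Q$. These cells $Q$ make up at least half of $I$. So an attack that never succeeds has children whose intervals have total length at least $2|I|$.

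The adversary runs an attack of depth $K$ on $[0,1]$. Since $Y_0=\emptyset$, round $1$ requests a set of measure $4^{-K}$. Let $S$ be the total length of the intervals of all attacks of depth less than $K$. The intervals of each depth cover $U$, so $S\ge K|U|$. The unsuccessful attacks among these contribute at most $S/2$, as their children are twice as long in total. So the successful ones contribute at least $S/2$.

The {\em variation} of a set of pairs $(x,i)$ is the sum over $i$ of the measure of those $x\in Y_i\triangle Y_{i-1}$ for which $(x,i)$ is in the set. The total variation is at most twice the player's payment. Consider a child attack on $Q^-$, started in a stage from $a$ to $e$, that succeeds at time $t$. Its {\em frame} is
\[
\bigl(Q\times(a,e]\bigr)\setminus\bigl(Q^-\times(a,t]\bigr).
\]
Frames are disjoint up to measure zero. Indeed, the boxes $Q\times(a,e]$ of siblings are disjoint, and the descendants of a successful attack lie in the part removed from its box.

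If $Q\subseteq Y_e$, the frame has variation at least $|Q|/2$, since at least that much of $Q\setminus Q^-$ lies outside $Y_a$. Otherwise $|Q\cap Y_e|=0$, and the frame has variation at least $|Y_t\cap Q^-|\ge|Q^-|/8$. So the total variation is at least $S/16$, and the player pays at least $S/32$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{worst}]
Fix $K$, let $z=2^{7K+9}\beta$ and $M=z^2$, and play the adversary of Lemma \ref{game}. To request a cell, present its two endpoints as a pair. The optimum is at most $|U|\le1$. We show that the ratio is at least $K/64$, so we may assume that the algorithm's cost never exceeds $K$.

Let $F_i$ be the algorithm's solution after round $i$, and regard its edges as intervals. Set $\sigma_i=z\lambda_i$ and $\sigma_0=0$. An edge of $F_i$ is {\em short} if its length is at most $\sigma_i$, and {\em long} otherwise. Let $c_i$ be the cost of the edges of $F_i$ with length in $(\sigma_{i-1},\sigma_i]$. The player's answer $Y_i$ is the union of the requested cells and the $i$-cells that are entirely covered by short edges of $F_i$.

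Suppose a requested cell $[s,t]$ has an interior point that no short edge covers. The component of $s$ under the short edges lies to the left of that point, so it must contain an endpoint of a long edge. Distinct cells give distinct components, and there are at most $K/\sigma_i$ long edges. So these exceptional cells have total length at most $2K/z$. In particular, $|Y_1|\le c_1+2K/z$.

For $i\ge2$, consider an $(i-1)$-cell that lies in $Y_i$, but neither in $Y_{i-1}$ nor in an exceptional cell. It meets a short edge of $F_i$ that was not a short edge of $F_{i-1}$. An edge of length $\ell$ meets $(i-1)$-cells of total length at most $\ell+2\lambda_{i-1}$. The edges counted in $c_i$ number at most $K/\sigma_{i-1}$, so they account for length at most $c_i+2K/z$. Any other such edge has length at most $\sigma_{i-1}$ and was inserted in round $i$. There are at most $\beta/\lambda_i$ of these, and they account for at most $2\beta\sigma_{i-1}/\lambda_i=2\beta/z$. Thus, for all $i$,
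\[
|Y_i\setminus Y_{i-1}|\le c_i+(4K+2\beta)/z .
\]

At most $2/\lambda_{i+1}$ pairs arrive after round $i$. So the edges counted in $c_i$ that are later deleted cost at most $2\beta\sigma_i/\lambda_{i+1}=2\beta/z$. The length ranges for different $i$ are disjoint. By Lemma \ref{game} and the choice of $z$,
\[
c(F_G)\ \ge\ \frac{K|U|}{32}-\frac{4G(K+\beta)}{z}\ \ge\ \frac{K|U|}{32}-\frac{K4^{-K}}{64}\ \ge\ \frac{K|U|}{64}.
\]
The instance has at most $M^G$ terminals, and $\log M^G\le2^{O(K)}\log\beta$. Taking the largest $K$ for which $M^G\le k$ proves the theorem.
\end{proof}

\section{Conclusion}
\label{sec:conc}

Theorems \ref{main} and \ref{tight} settle, up to constant factors, the trade-off between the competitive ratio and the total number of deletions. Our constants are large, and we have not tried to reduce them.

Two questions about worst-case recourse remain. We do not know whether the bound $\log\log k$ of Theorem \ref{worst} can be attained with $O(1)$ changes per pair. Also, its proof limits insertions as well as deletions. It leaves open whether a constant ratio is possible for Steiner forest with one deletion per pair and unrestricted insertions.

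Finally, we have not considered penalties. It would be interesting to know what recourse can achieve for the prize-collecting constrained forest problem of \cite{QUW}.

\end{document}
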